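\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\PP{{\mathbf P}}
\def\CC{{\mathbb C}}
\def\OO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\E{\mathcal{E}}
\def\Wr{\mathrm{Wr}}
\def\Sym{\mathrm{Sym}}

\begin{document}

\title{\bf Syzygies of general curves of speciality at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper studies the syzygies of a general curve in projective space by
specializing to a rational cuspidal curve embedded by a linear differential
operator. Koszul classes on such a curve can be integrated. Their primitives
satisfy first order differential equations, whose solutions are governed by
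vector bundles on a projective space. The main result (Theorem \ref{main})
establishes property $(N_p)$ for general curves with $h^1(\OO_C(1))\leq 1$, under
an explicit bound which is uniform in $p$, the genus and the degree. For degree
$d\geq r^{3/2}+r$ in $\PP^r$, we deduce that the minimal resolution has the
expected shape outside at most three diagonals of the Betti table. We work over
$\CC$.

The question arises from the use of syzygies in the birational geometry of moduli
spaces. In \cite{Fa}, Farkas considers the condition $K_{i,2}(C,L)\neq 0$ in two
situations where it is virtually divisorial. Linear series with Brill-Noether
number zero lead to loci $\mathcal Z_{g,i}\subset \mathcal M_g$, and nonspecial
line bundles lead to loci $\mathfrak{Syz}_{g,n}\subset \mathcal M_{g,n}$. Behind
both constructions lies the expectation that a general curve in $\PP^r$ satisfies
$(N_p)$ for as long as its Hilbert function permits (see also \cite{AF}). For
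$p=0$ this is the Maximal Rank Theorem for quadrics (cf. \cite{BE}, \cite{Fa},
\cite{La}), and for canonical curves it is Voisin's theorem \cite{V1}, \cite{V2}.
For a general nonspecial line bundle, Farkas and Kemeny \cite{FK} determined when
$(N_p)$ holds in the range $d\geq 2g+p+1-\mathrm{Cliff}(C)$ of the Secant
Conjecture; see \cite{LLP} for Betti numbers in large degree. That range forces
$d<3r$. We allow the ratio $d/r$ to be arbitrary.

Let $g\geq 1$, $r\geq 2$ and $\sigma\in\{0,1\}$, and put $d:=g+r-\sigma$. By a
\emph{general curve of speciality $\sigma$} in $\PP^r$ we mean a pair $(C,L)$ in
which $C$ is general of genus $g$ and $L$ is as follows. For $\sigma=0$, it is a
general line bundle of degree $d$. For $\sigma=1$, we require $g\geq r+1$ and take
$L=K_C(-E)$, with $E$ a general effective divisor of degree $g-r-1$. We write
$b_{p,q}:=\dim K_{p,q}(C,L)$. Property $(N_p)$ means that $b_{j,q}=0$ for $j\leq p$
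and $q\geq 2$. For $0\leq p<r$, Riemann-Roch gives
\begin{equation}\label{euler}
b_{p+1,1}-b_{p,2}=(p+1)\binom{r}{p+1}\Bigl(\frac{r+1}{p+2}-\frac dr\Bigr)+\sigma\binom rp .
\end{equation}

\begin{theorem}\label{main}
Let $(C,L)$ be a general curve of degree $d$ and speciality $\sigma\leq 1$ in
$\PP^r$. If $k\geq 2$ and $p\geq 0$ are integers such that
$$d\leq kr\qquad\mbox{and}\qquad r+\sigma\geq k(p+3)-3,$$
then $L$ satisfies property $(N_p)$.
\end{theorem}

For $k=2$ the theorem gives new proofs of known results. The case $\sigma=1$ is
Voisin's theorem, and the case $\sigma=0$, $d=2r$ is due to Farkas and Kemeny. In
general, when $\sigma=0$ and $d=kr$, formula (\ref{euler}) shows that $(N_p)$
requires $r\geq k(p+2)-1$. Thus the bound loses at most one step in $p$, and for
two residue classes of $r$ modulo $k$ it loses nothing:

\begin{corollary}\label{exact}
Let $k\geq 2$, $p\geq 0$, and let $r$ be $k(p+3)-3$ or $k(p+3)-2$. A general
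nonspecial curve of degree $kr$ in $\PP^r$ satisfies $(N_p)$ and fails $(N_{p+1})$.
\end{corollary}

In terms of the genus, we obtain a counterpart for general pairs of Green's bound
$d\geq 2g+p+1$ from \cite{Gr}.

\begin{corollary}\label{genus}
For all $g\geq 1$ and $p\geq 0$, a general line bundle of degree
$$d\geq g+\sqrt{(p+3)g}+2p+6$$
on a general curve of genus $g$ satisfies $(N_p)$.
\end{corollary}

By (\ref{euler}), the inequality $d\geq g+\sqrt{(p+2)g}$ is necessary. The
computation that proves Theorem \ref{main} also yields a complementary statement
about the linear strand.

\begin{proposition}\label{linear}
Let $(C,L)$ be a general curve of degree $d$ and speciality $\sigma\leq 1$ in
$\PP^r$. If $k\geq 2$, $d\geq kr$ and $r\leq kp$, then $K_{p,1}(C,L)=0$.
\end{proposition}

When one of $b_{p+1,1}$ and $b_{p,2}$ vanishes, the other is given by
(\ref{euler}). The two results therefore determine nearly the whole Betti table.

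\begin{corollary}\label{table}
For a general curve of degree $d\geq 2r$ and speciality at most one in $\PP^r$,
the number of integers $p$ with $b_{p+1,1}\cdot b_{p,2}\neq 0$ is at most two if
$r$ divides $d$, and at most three if $d\geq r^{3/2}+r$.
\end{corollary}

For instance, take $\sigma=0$, $r+1=k(i+2)$ and $d=kr$. These are among the
values for which $\mathfrak{Syz}_{g,d}$ is defined in \cite{Fa}. We find that
$(N_{i-1})$ holds and that $b_{p,1}=0$ for $p\geq i+2$. So the resolution is pure,
except possibly for the single pair $b_{i+1,1}=b_{i,2}$.

These results fall short of the full expectation in two respects. For $k\geq 3$
we do not decide whether this last pair vanishes. We also prove no vanishing in
speciality at least two, so we do not show that the loci $\mathcal Z_{g,i}$ are
divisors. The obstacle is described in Remark \ref{limit}.

Rational cuspidal curves were brought into Brill-Noether theory by Eisenbud and
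Harris \cite{EH}. Their use for Green's Conjecture was proposed by O'Grady and by
Buchweitz and Schreyer (cf. \cite{Ei}), and carried out by Aprodu, Farkas,
Papadima, Raicu and Weyman \cite{AFPRW}. That paper is the closest in method to
this one: for $s=1$, Lemma \ref{untwisted}(1) below is their vanishing theorem for
the Koszul module of the Wronskian. Lemma \ref{twisted} is a standard application
of the Buchsbaum-Rim complex \cite{BR}. Our differential operators resemble those
attached to spaces of quasi-exponentials, as in \cite{MTV}.

Section 2 treats the differential equations. In Section 3 we construct the
curves and bound their Koszul cohomology. The results above are deduced in
Section 4.

\section{A differential equation and its vector bundle}

We fix an integer $s\geq 1$ and write $\cP_a$ for the space of polynomials in one
variable of degree at most $a$. For $m\geq 0$, let $S:=\CC[f_0,\ldots,f_m]$ and
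$f(t):=\sum f_it^i$. We view $\PP^m=\mathrm{Proj}\,S$ as the space of nonzero
polynomials $f\in\cP_m$ up to scalars. For each $t\in \CC$, both $f(t)$ and $f'(t)$
are elements of $S_1$.

Let $A$ be a finite dimensional space of holomorphic functions of $t$ on a
connected open subset of $\CC$, and let $e\geq 1$. We denote by $\Theta(A,m,e)$
the space of all $\theta\in A\otimes S_e^\vee$ such that
\begin{equation}\label{ode}
\theta'(t)\bigl(f(t)G\bigr)=s\,\theta(t)\bigl(f'(t)G\bigr)\qquad\mbox{for all }t\mbox{ and all }G\in S_{e-1}.
\end{equation}
Choose a finite dimensional space $B$ containing $u'f-suf'$ for all $u\in A$ and
$f\in\cP_m$. The formula $u\mapsto u'f-suf'$ defines a map of bundles on $\PP^m$,
$$\delta:A\otimes\OO(-1)\longrightarrow B\otimes\OO .$$
By transposition,
\begin{equation}\label{coker}
\Theta(A,m,e)^\vee=\mathrm{Coker}\bigl\{\delta^\vee:B^\vee\otimes S_{e-1}\longrightarrow A^\vee\otimes S_e\bigr\}.
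\end{equation}
Since $u'f-suf'=f^{s+1}(u/f^s)'$, the kernel of $\delta$ at $[f]$ is
$A\cap\CC f^s$.

\begin{lemma}\label{twisted}
If $A$ contains no nonzero polynomial and $e\geq\dim A$, then $\Theta(A,m,e)=0$.
\end{lemma}

\begin{proof}
Set $\alpha:=\dim A$. The map $\delta$ is injective on each fibre, and the union
of the images of the fibres is a cone of dimension at most $\alpha+m$. Hence
$\delta$ remains injective on fibres when $B$ (enlarged first if necessary) is
replaced by a general quotient of dimension $\alpha+m$. This replacement can only
increase the cokernel (\ref{coker}).

Now $\cN:=\mathrm{Coker}(\delta)$ is a vector bundle of rank $m$, and the cokernel
(\ref{coker}) embeds in $H^1(\cN^\vee(e-1))$. If $m=0$ we are done. Otherwise
$\det\cN=\OO(\alpha)$, so
$$\cN^\vee(e-1)=\wedge^{m-1}\cN\otimes\OO(e-1-\alpha).$$
The bundle $\wedge^{m-1}\cN$ has a left resolution whose $i$-th term is
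$\wedge^{m-1-i}B\otimes\Sym^iA\otimes\OO(-i)$, for $0\leq i\leq m-1$. It suffices
that $H^{i+1}(\OO(e-1-\alpha-i))=0$ for these $i$. This is automatic for $i<m-1$,
and for $i=m-1$ it holds because $e\geq\alpha$.
\end{proof}

\begin{lemma}\label{untwisted}
Let $m\geq 1$ and $\Theta:=\Theta(\cP_{sm},m,e)$.
\begin{enumerate}
\item If $m=1$ or $e\geq sm-1$, then $\dim\Theta\leq\binom{e+s+m}{m}$.
\item If $m\geq 2$ and $e\leq s(m-1)$, then
$$\dim\Theta=(sm+1)\binom{e+m}{m}-\bigl((s+1)m-1\bigr)\binom{e+m-1}{m}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A:=\cP_{sm}$. The coefficient of $t^{(s+1)m-1}$ in $u'f-suf'$ vanishes, so
we may take $B:=\cP_{(s+1)m-2}$. At every point $[f]$ the kernel of $\delta$ is
the line spanned by $f^s$. We obtain an exact sequence of vector bundles
$$0\longrightarrow\OO(-s-1)\longrightarrow A\otimes\OO(-1)\stackrel{\delta}\longrightarrow B\otimes\OO\longrightarrow\cN\longrightarrow0,$$
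where $\cN$ has rank $m-1$ and determinant $\OO(s(m-1))$. Dualizing and twisting
gives
$$0\longrightarrow\cN^\vee(e-1)\longrightarrow B^\vee\otimes\OO(e-1)\longrightarrow A^\vee\otimes\OO(e)\longrightarrow\OO(e+s)\longrightarrow0 .$$
If $H^1(\cN^\vee(e-1))=0$, then the cokernel (\ref{coker}) embeds in $S_{e+s}$,
which is the bound in (1). If $H^0(\cN^\vee(e-1))=0$, then the map in
(\ref{coker}) is injective, which is the formula in (2). For $m=1$ we have
$\cN=0$, so assume $m\geq 2$.

We have $\cN^\vee(e-1)=\wedge^{m-2}\cN\otimes\OO(\nu)$, with $\nu:=e-1-s(m-1)$. Let
$\cT$ be the image of $\delta$. Then $\wedge^{m-2}\cN$ has a left resolution with
terms $\wedge^{m-2-i}B\otimes\Sym^i\cT$, for $0\leq i\leq m-2$. There are also
exact sequences
$$0\longrightarrow\Sym^{i-1}A\otimes\OO(-i-s)\longrightarrow\Sym^iA\otimes\OO(-i)\longrightarrow\Sym^i\cT\longrightarrow0 .$$

For (1) it is enough that $H^{i+1}(\Sym^i\cT\otimes\OO(\nu))=0$ for
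$0\leq i\leq m-2$. Line bundles on $\PP^m$ have no intermediate cohomology, so
the only group to check is $H^m(\OO(\nu-m+2-s))$. It vanishes when $\nu\geq s-2$,
that is, when $e\geq sm-1$.

For (2) it is enough that $H^i(\Sym^i\cT\otimes\OO(\nu))=0$ for $0\leq i\leq m-2$.
Here the only group to check is $H^0(\OO(\nu))$, and $\nu<0$.
\end{proof}

\section{Cuspidal curves embedded by differential operators}

Fix integers $a>s\geq 1$ and $\sigma\in\{0,1,s\}$, and set $r:=a-\sigma$. We regard
$\cP_a$, in the variable $z$, as $H^0(\PP^1,\OO(a))$. For $\sigma<i\leq s$, choose
distinct points $x_i\in\CC$ and integers $c_i$ with $s-1\leq c_i\leq a$. We
consider functions
$$w_i:=P_i\exp(\phi_i),\qquad P_i\in\cP_a,\qquad 1\leq i\leq s,$$
of the following form. For $i\leq\sigma$ we put $\phi_i:=0$. For $i>\sigma$ we put
$\phi_i:=\beta_i/(z-x_i)$ with $\beta_i\neq 0$, and require $P_i$ to vanish to
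order exactly $c_i$ at $x_i$. In that case $w_i$ is a holomorphic section of
$\OO(a)$ on $\PP^1-\{x_i\}$, and
\begin{equation}\label{order}
\mathrm{ord}_{x_i}\bigl(\exp(-\phi_i)\,w_i^{(j)}\bigr)=c_i-2j\qquad\mbox{for all } j\geq 0.
\end{equation}
Let $W$ be the span of the $w_i$. The Wronskian of $j$ local sections of $\OO(a)$
is a local section of $\OO(j(a-j+1))$. By (\ref{order}), the rational function
$$\Omega:=\exp\Bigl(-\sum_i\phi_i\Bigr)\,\Wr(w_1,\ldots,w_s)\prod_{i>\sigma}(z-x_i)^{2s-2-c_i}$$
is therefore a polynomial of degree at most
$$g:=s(a-s+1)+\sum_{i>\sigma}(2s-2-c_i).$$

\begin{lemma}\label{simple}
The $P_i$ and $\beta_i$ can be chosen so that $\Omega$ has $g$ distinct zeros, all
in $\CC$ and different from the $x_i$.
\end{lemma}

\begin{proof}
Suppose $\sigma=s$. The Wronskian defines a morphism from the Grassmannian of
$s$-dimensional subspaces of $\cP_a$ to $\PP(\cP_g)$. Both varieties have dimension
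$g$, and the morphism is given by sections of the Pl\"ucker bundle. Hence it is
finite and surjective.

Suppose $\sigma\leq 1$, and replace each $\beta_i$ by $N\beta_i$. Then $\Omega$
becomes a polynomial in $N$ of degree $\binom s2$, with leading coefficient
$$\prod_iP_i\cdot\prod_{i<j}(\phi_j'-\phi_i')\cdot\prod_{i>\sigma}(z-x_i)^{2s-2-c_i}.$$
Up to a nonzero constant, this equals
$$\prod_{i\leq\sigma}P_i\cdot\prod_{i>\sigma}\frac{P_i}{(z-x_i)^{c_i}}\cdot\prod_{\sigma<i<j}\bigl(\beta_i(z-x_j)^2-\beta_j(z-x_i)^2\bigr).$$
For general $P_i$ and $\beta_i$, this polynomial has degree $g$ and has simple
zeros away from the $x_i$. The same then holds for $\Omega$ when $N\gg0$.
\end{proof}

We fix such a choice. Let $C$ be the rational curve of arithmetic genus $g$
obtained from $\PP^1$ by creating an ordinary cusp at each zero $y$ of $\Omega$.
Consider the differential operator with rational coefficients
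$$Dv:=\frac{\Wr(w_1,\ldots,w_s,v)}{\Wr(w_1,\ldots,w_s)}
=v^{(s)}-\frac{\Wr(w_1,\ldots,w_s)'}{\Wr(w_1,\ldots,w_s)}\,v^{(s-1)}+\cdots .$$
Its space of solutions is $W$. The $w_i$ with $i>\sigma$ have essential
singularities at distinct points, so the kernel of $D$ on $\cP_a$ is
$W_0:=\langle w_1,\ldots,w_\sigma\rangle$. Set
$$V:=D(\cP_a)\cong\cP_a/W_0,\qquad\dim V=r+1,$$
and let $L$ be the $\OO_C$-submodule of $\CC(z)$ generated by $V$.

\begin{lemma}\label{bundle}
The sheaf $L$ is a line bundle on $C$, of degree
\begin{equation}\label{degree}
d=g+r-\sigma=(s+1)r-\sum_{i>\sigma}(c_i-s+1).
\end{equation}
Moreover, if $y$ is a cusp and $v\in\cP_a$ is congruent modulo $(z-y)^s$ to an
element of $W$, then the section $Dv$ of $L$ vanishes at $y$.
\end{lemma}

\begin{proof}
At a cusp $y$ the Wronskian of $W$ has a simple zero. So the vanishing orders of
$W$ at $y$ are $0,1,\ldots,s-2,s$, and the coefficients of $D$ have at most simple
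poles. It follows that $u_y:=D\bigl((z-y)^{s-1}\bigr)$ has a simple pole at $y$,
and that $D$ sends multiples of $(z-y)^{s+1}$ to multiples of $z-y$. Every
$v\in\cP_a$ is congruent to $\lambda(z-y)^{s-1}$, for some $\lambda\in\CC$, modulo
$W$ and $(z-y)^{s+1}$. Therefore
$$Dv\in\bigl(\lambda+(z-y)^2\OO_{\PP^1,y}\bigr)u_y .$$
Thus $L_y=\OO_{C,y}\,u_y$. If $v$ is congruent modulo $(z-y)^s$ to an element of
$W$, then $\lambda=0$, which proves the last assertion.

To find the degree, view the $Dv$ as rational sections of $\OO(a-2s)$. Away from
the cusps and the $x_i$, and in particular at $\infty$, they are regular. They
have no common zero there, because $\cP_a$ generates $s$-jets.

Near $x_i$, expand both Wronskians along the column of $w_i$. Write $\widehat w$
for the remaining $s-1$ functions. By (\ref{order}), the leading terms are, up to
sign, $w_i^{(s)}\Wr(\widehat w,v)$ and $w_i^{(s-1)}\Wr(\widehat w)$. Since
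$\Omega(x_i)\neq0$, we have $\Wr(\widehat w)(x_i)\neq0$. Hence $Dv$ has a pole of
order at most $2$ at $x_i$, with equality for general $v$.

Altogether $\deg L=a-2s+2(s-\sigma)+g$, which gives (\ref{degree}).
\end{proof}

Let $M$ be the kernel of $V\otimes\OO_C\to L$, and put
$\E_n:=\wedge^{n-1}M\otimes L$. There is an exact sequence
\begin{equation}\label{wedge}
0\longrightarrow\wedge^nM\longrightarrow\wedge^nV\otimes\OO_C\longrightarrow\E_n\longrightarrow0 .
\end{equation}
For $J\subset\{\sigma+1,\ldots,s\}$ with $j:=|J|\leq n$, define
$$A_J:=\prod_{i\in J}\frac{\exp(\phi_i(t))}{(t-x_i)^{s-1}}\cdot\cP_{s(n-j)+(s-1)j},\qquad
\Theta_J:=\Theta\bigl(A_J,\ n-j,\ a+1-s-n+j\bigr).$$
The next estimate is the heart of the paper.

\begin{proposition}\label{key}
For $1\leq n\leq a-s$ one has
$$h^1(C,\E_n)+\binom{r+1}{n}\leq\sum_J\dim\Theta_J .$$
\end{proposition}

\begin{proof}
\emph{Step 1: integration.} The forms $dt/(t-y)^2$, where $y$ runs over the cusps,
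are a basis of $H^0(\omega_C)$. By Serre duality and (\ref{wedge}), the space
$H^1(\E_n)^\vee$ consists of the forms
$$\gamma=\sum_y\gamma_y\frac{dt}{(t-y)^2},\qquad\gamma_y\in\wedge^nV^\vee,$$
which vanish on the subbundle $\wedge^nM$. The form $dt/(t-y)^2$ generates
$\omega_C$ at $y$, while the other basis elements vanish in that fibre. Hence
$\gamma_y$ vanishes on the fibre of $\wedge^nM$ at $y$.

Let $\mathcal G$ be the space of all primitives of such forms,
$$\Gamma(t)=\Gamma_0-\sum_y\frac{\gamma_y}{t-y},\qquad\Gamma_0\in\wedge^nV^\vee .$$
Its dimension is the left hand side of the inequality. We pull $\Gamma(t)$ back to
an alternating $n$-form on $\cP_a$. It is holomorphic at $t=\infty$, it is killed
by contraction with $W_0$, and it has the following two properties.
\begin{itemize}
\item[(a)] For general $t$, we have $\Gamma'(t)(v_1\wedge\cdots\wedge v_n)=0$
whenever each $v_l$ is congruent to an element of $W$ modulo $(z-t)^{s+1}$.
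Indeed, $(Dv_l)(t)=0$ for such $v_l$.
\item[(b)] The residue of $\Gamma$ at a cusp $y$ vanishes on
$v_1\wedge\cdots\wedge v_n$ whenever each $v_l$ is congruent to an element of $W$
modulo $(z-y)^s$. This follows from Lemma \ref{bundle}.
\end{itemize}

\emph{Step 2: the components of $\Gamma$.} We use Hermite reciprocity in the
following form. The space $\wedge^m\cP_a$ consists of the alternating polynomials
in $z_1,\ldots,z_m$ of degree at most $a$ in each variable. Divide by the
Vandermonde determinant, express the quotient in terms of the coefficients of
$f(t)=\prod_l(t-z_l)$, and homogenize. This gives an isomorphism
$\wedge^m\cP_a\cong S_{a+1-m}$, under which
$$\wedge^m\bigl((z-t)^h\cP_{a-h}\bigr)=f(t)^h\,S_{a+1-m-h}.$$

Let $T_i(t)\in\cP_a$ be the Taylor polynomial of degree $s$ of $w_i$ at $t$, and
let $T_J:=\bigwedge_{i\in J}T_i$. With $m:=n-|J|$ and $e:=a+1-s-m$, define
$\theta_J(t)\in S_e^\vee$ by
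$$\theta_J(t)(F):=\Gamma(t)\bigl(T_J(t)\wedge f(t)^sF\bigr).$$
For general $t$ the Wronskian of $W$ does not vanish, so
$$\cP_a=W_0\oplus\langle T_i(t):i>\sigma\rangle\oplus(z-t)^s\cP_{a-s}.$$
Hence $\Gamma=0$ if all the $\theta_J$ vanish. Order the subsets $J$ compatibly
with inclusion, and filter $\mathcal G$ by the successive vanishing of the
$\theta_J$. The proposition then reduces to the following statement.

\smallskip
\noindent\textbf{Claim:} \emph{If $\theta_{J'}=0$ for every proper subset $J'$ of
$J$, then $\theta_J\in\Theta_J$.}
\smallskip

Under this hypothesis, multilinearity shows that $\theta_J(t)$ does not change
when the vectors $T_i(t)$ are altered by elements of $(z-t)^s\cP_{a-s}$. We use
this freedom in both remaining steps.

\emph{Step 3: the poles of $\theta_J$.} The function
$\exp(-\sum_{i\in J}\phi_i(t))\,\theta_J(t)$ is rational. Its poles can only lie at
the cusps, at the $x_i$ with $i\in J$, and at $\infty$.

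At a cusp the pole is at most simple, and the residue vanishes by (b).

Near $x_i$, replace $T_i(t)$ by the Taylor polynomial of degree $s-1$. By
(\ref{order}), its coefficients are $\exp(\phi_i(t))$ times rational functions of
order at least $c_i-2(s-1)\geq-(s-1)$. So the pole at $x_i$ has order at most
$s-1$.

Near $\infty$, each $w_i$ is a holomorphic section of $\OO(a)$. Replace $T_i(t)$ by
$z^a$ times the Taylor polynomial of degree $s-1$ of $z^{-a}w_i$ at $t$, taken in
the coordinate $1/z$. This vector of $\cP_a$ depends holomorphically on $t$ at
$\infty$, and so does $\Gamma$. Hence $\theta_J(t)=O(t^{sm})$.

These bounds say exactly that $\theta_J\in A_J\otimes S_e^\vee$.

\emph{Step 4: the differential equation.} For $G\in S_{e-1}$, differentiate the
identity
$$\theta_J(t)\bigl(f(t)G\bigr)=\Gamma(t)\bigl(T_J(t)\wedge f(t)^{s+1}G\bigr)$$
with respect to $t$. On the right, the term involving $\Gamma'$ vanishes by (a).
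The terms involving
$$T_i'(t)=w_i^{(s+1)}(t)\,(z-t)^s/s!$$
are values of $\theta_{J-\{i\}}$, so they vanish too. What remains is
$$\theta_J'(fG)+\theta_J(f'G)=(s+1)\,\theta_J(f'G).$$
This is (\ref{ode}), and the Claim is proved.
\end{proof}

\section{The syzygies of a general curve}

Let $L$ be a globally generated line bundle on a smooth curve, with
$V=H^0(L)$ of dimension $r+1$ and $h^1(L)=\sigma\leq 1$. Define $M$ and $\E_n$ as
above. We recall the standard description of Koszul cohomology (cf. \cite{AF},
Section 2):
$$K_{p,1}=H^0(\E_{p+1})/\wedge^{p+1}V,$$
$$K_{p,q}=\mathrm{Ker}\bigl\{H^1(\wedge^{p+1}M\otimes L^{q-1})\to\wedge^{p+1}V\otimes H^1(L^{q-1})\bigr\}.$$
For $j\leq r$, the map $\wedge^jV^\vee\to H^0(\wedge^jM^\vee)$ is injective. Indeed,
a form in its kernel is divisible by all the evaluation functionals, and these
span $V^\vee$. Since $\sigma\leq1$, duality shows that
\begin{equation}\label{onto}
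H^1(\wedge^jM\otimes L)\longrightarrow\wedge^jV\otimes H^1(L)\quad\mbox{is surjective for }j\leq r.
\end{equation}
Consequently, for $p<r$,
\begin{equation}\label{b2}
b_{p,2}=h^1(\E_{p+2})-\sigma\binom{r+1}{p+1},
\end{equation}
and (\ref{euler}) follows by computing $\chi(\E_{p+2})$. The cokernel of the map in
(\ref{onto}) is $H^1(\wedge^{j-1}M\otimes L^2)$. Hence
$H^1(\wedge^{p+1}M\otimes L^{q-1})=0$ and $b_{p,q}=0$ whenever $q\geq3$ and
$p\leq r-2$.

\begin{lemma}\label{smooth}
Let $Y$ be a connected projective curve with at worst nodes and ordinary cusps.
Let $L$ be a globally generated line bundle of degree $d$ on $Y$, with
$h^0(L)=r+1$ and $h^1(L)=\sigma\leq1$, whose Petri map
$$H^0(L)\otimes H^0(\omega_Y\otimes L^{-1})\longrightarrow H^0(\omega_Y)$$
is injective. Then the numbers $h^i(\E_n)$ for the general curve of degree $d$ and
speciality $\sigma$ in $\PP^r$ are at most the corresponding numbers for $(Y,L)$.
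\end{lemma}

\begin{proof}
Take a one-parameter smoothing of $Y$. The relative Picard space is smooth over
the base. Near $L$, the locus where $h^1\geq\sigma$ is cut out by $\sigma(r+1)$
equations. Injectivity of the Petri map says that their differentials are
independent along the central fibre. So $L$ deforms to the nearby smooth curves
with $h^0$ constant, and the bundles $\E_n$ deform with it. The family of smooth
pairs of degree $d$ with $h^1(L)=\sigma\leq 1$ is irreducible, and the lemma
follows by semicontinuity.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.} We may assume that $k\geq2$ is minimal
subject to $d\leq kr$. Put $s:=k-1$ and $a:=r+\sigma$. The hypothesis reads
$$a\geq(s+1)(p+2)+s-2,$$
and in particular $a\geq 3s$.

We first choose the integers $c_i$ so that (\ref{degree}) gives the required
degree. If $s=\sigma=1$, then $d=2r$ and there is nothing to choose. Otherwise we
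must write $kr-d$, which lies between $0$ and $r-1$, as a sum of $s-\sigma$
integers from the interval $[0,a-s+1]$. For $s\leq2$ this is possible because
$a-s+1\geq r-1$. For $s\geq3$ there are at least two summands, and
$2(a-s+1)\geq r$. Let $(C,L,V)$ be the resulting cuspidal curve from Section 3.

Let $1\leq n\leq p+2$, so that $a\geq(s+1)n+s-2$ and $n\leq a-s$. Suppose
$j=|J|\geq1$. Then every nonzero element of $A_J$ has an essential singularity.
Moreover, with $e=a+1-s-n+j$,
$$e-\dim A_J=a-s-(s+1)n+2j\geq2j-2\geq0 .$$
Thus $\Theta_J=0$ by Lemma \ref{twisted}. For $J=\emptyset$ we have
$A_J=\cP_{sn}$ and $e=a+1-s-n\geq sn-1$. Lemma \ref{untwisted}(1) gives
$\dim\Theta_\emptyset\leq\binom{a+1}{n}$. By Proposition \ref{key},
\begin{equation}\label{bound}
h^1(C,\E_n)\leq\binom{r+1+\sigma}{n}-\binom{r+1}{n}=\sigma\binom{r+1}{n-1}.
\end{equation}

For $n=1$ this says that $h^1(L)\leq\sigma$. As $\chi(L)=r+1-\sigma$, we get
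$V=H^0(L)$ and $h^1(L)=\sigma$. The Petri map is injective because $C$ is integral
and $\sigma\leq 1$. By Lemma \ref{smooth}, the bound (\ref{bound}) holds for the
general curve as well. Now (\ref{b2}) gives $b_{j,2}=0$ for all $j\leq p$. Since
$r\geq 2p+2$, we also have $b_{j,q}=0$ for $j\leq p$ and $q\geq3$.
\hfill$\Box$

\medskip
\noindent\emph{Proof of Proposition \ref{linear}.} For $p\geq r$ the vanishing is
immediate, since $\E_{r+1}=\OO$ and $\E_n=0$ for $n>r+1$. Assume $p<r$, and put
$n:=p+1$ and $s:=k-1$. We use the curve $(C,L,V)$ of Section 3 in which all $s$
functions $w_i$ are polynomials and $a=r+s$. Its degree is $kr$, and only
$J=\emptyset$ occur in Proposition \ref{key}. Applied to $\E_1$, together with
Lemma \ref{untwisted}(1), that proposition gives $h^1(L)\leq s$. Hence $V=H^0(L)$
and $h^1(L)=s$.

For $\E_n$ we have $e=r-p\leq s(n-1)$, so Lemma \ref{untwisted}(2) applies:
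$$h^1(\E_n)\leq sn\binom{r+1}{n}-(kn-1)\binom rn .$$
Adding $\chi(\E_n)=(r+2-kn)\binom{r}{n-1}$, we find
$h^0(\E_n)\leq\binom{r+1}{n}$. Equivalently, the kernel of the Koszul map
\begin{equation}\label{koszul}
\wedge^pV\otimes V\longrightarrow\wedge^{p-1}V\otimes\CC(z)
\end{equation}
is $\wedge^{p+1}V$.

It remains to adjust the speciality and the degree without changing $V$. A
nonzero section of $\omega_C\otimes L^{-1}$ cannot vanish at every cusp, for
degree reasons. Normalize a cusp at which some section is nonzero, and pull back
$L$. This lowers $h^1(L)$ by one and raises $\chi(L)$ by one, so $H^0(L)$ is
unchanged. After $s-\sigma$ such steps we reach an integral curve $C'$ with
$h^1(L)=\sigma$.

Next attach $d-kr$ disjoint copies of $\PP^1$, each meeting $C'$ at two general
points and mapping isomorphically to the line joining their images. On the
resulting curve $Y$ we still have $H^0(L)=V$ and $h^1(L)=\sigma$. When $\sigma=1$,
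the section of $\omega_Y\otimes L^{-1}$ is nonzero on $C'$, so the Petri map is
injective. Finally, $H^0(Y,\E_n)$ is contained in the kernel of (\ref{koszul}), and
we conclude by Lemma \ref{smooth}.
\hfill$\Box$

\medskip
\noindent\emph{Proof of the corollaries.} In Corollary \ref{exact}, property
$(N_p)$ comes from Theorem \ref{main}. As $r+1<k(p+3)$, formula (\ref{euler})
gives $b_{p+1,2}>0$.

In Corollary \ref{genus}, take $r=d-g$ and $k=\lceil d/r\rceil<g/r+2$. Then
$$k(p+3)<\frac{(p+3)g}{r}+2p+6\leq\sqrt{(p+3)g}+2p+6\leq r,$$
so Theorem \ref{main} applies.

In Corollary \ref{table}, let $k_-=\lfloor d/r\rfloor$ and $k_+=\lceil d/r\rceil$.
If $b_{p+1,1}$ and $b_{p,2}$ are both nonzero, then Theorem \ref{main} and
Proposition \ref{linear} give
$$\frac{r+3}{k_+}-3<p<\frac{r}{k_-}-1 .$$
This interval has length less than $2$ if $k_-=k_+$, and less than $3$ if
$k_-\geq\sqrt r$. The latter condition holds when $d\geq r^{3/2}+r$.
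\hfill$\Box$

\begin{remark}\label{limit}
For $\sigma=s$ the curves of Section 3 have $g=s(r+1)$ and $d=(s+1)r$. The
inequality $a\geq(s+1)(p+2)+s-2$ then becomes $r\geq 2s+sp+p$, whose case of
equality defines $\mathcal Z_{g,p}$ in \cite{Fa}. However, the estimate supplied by
Proposition \ref{key} is now
$$h^1(\E_n)\leq\sum_{j\geq1}\binom sj\binom{r+1}{n-j},$$
and the vanishing of $K_{p,2}$ would require the terms with $j\geq2$ to be absent.
Some such loss is to be expected. Rational cuspidal curves lie on degenerate $K3$
surfaces (cf. \cite{AFPRW}), and $\mathcal Z_{10,0}$ is precisely the divisor of
$K3$ sections \cite{FP}. To reach speciality two, the method would have to be
combined with a deformation leaving the $K3$ locus, and we have not been able to do
this.
\end{remark}

\begin{thebibliography}{AFPRW}

\bibitem[AF]{AF} M. Aprodu and G. Farkas, \emph{Koszul cohomology and applications
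to moduli}, arXiv:0811.3117.

\bibitem[AFPRW]{AFPRW} M. Aprodu, G. Farkas, \c S. Papadima, C. Raicu and
J. Weyman, \emph{Koszul modules and Green's Conjecture}, Invent. Math. 218 (2019).

\bibitem[BE]{BE} E. Ballico and Ph. Ellia, \emph{The maximal rank conjecture for
non-special curves in $\PP^n$}, Math. Z. 196 (1987).

\bibitem[BR]{BR} D. Buchsbaum and D. S. Rim, \emph{A generalized Koszul complex
II. Depth and multiplicity}, Trans. Amer. Math. Soc. 111 (1964).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Green's conjecture: an orientation for
algebraists}, in: Free resolutions in commutative algebra and algebraic geometry,
Jones and Bartlett, 1992.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{Divisors on general curves and
cuspidal rational curves}, Invent. Math. 74 (1983).

\bibitem[Fa]{Fa} G. Farkas, \emph{Koszul divisors on moduli spaces of curves},
Amer. J. Math. 131 (2009).

\bibitem[FK]{FK} G. Farkas and M. Kemeny, \emph{The generic Green-Lazarsfeld Secant
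Conjecture}, Invent. Math. 203 (2016).

\bibitem[FP]{FP} G. Farkas and M. Popa, \emph{Effective divisors on
$\overline{\mathcal M}_g$, curves on $K3$ surfaces, and the Slope Conjecture},
J. Algebraic Geom. 14 (2005).

\bibitem[Gr]{Gr} M. Green, \emph{Koszul cohomology and the geometry of projective
varieties}, J. Differential Geom. 19 (1984).

\bibitem[La]{La} E. Larson, \emph{The Maximal Rank Conjecture}, arXiv:1711.04906.

\bibitem[LLP]{LLP} J. Lee, L. Li and J. Park, \emph{Graded Betti numbers of general
curves of large degree}, arXiv:2609.11161.

\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov and A. Varchenko, \emph{On reality
property of Wronski maps}, arXiv:0710.5856.

\bibitem[V1]{V1} C. Voisin, \emph{Green's generic syzygy conjecture for curves of
even genus lying on a $K3$ surface}, J. Eur. Math. Soc. 4 (2002).

\bibitem[V2]{V2} C. Voisin, \emph{Green's canonical syzygy conjecture for generic
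curves of odd genus}, Compositio Math. 141 (2005).

\end{thebibliography}

\end{document}
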